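\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{MT}{Main Theorem}
\newtheorem*{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\renewcommand{\theenumi}{\roman{enumi}}

\def\defi{\textsf}
\def\eps{\varepsilon}
\def\C{\mathbb{C}} \def\F{\mathbb{F}} \def\Q{\mathbb{Q}}
\def\R{\mathbb{R}} \def\Z{\mathbb{Z}} \def\TT{\mathbb{T}}
\def\Qbar{\overline{\Q}}
\def\Ac{\mathcal{A}} \def\Jc{\mathcal{J}} \def\Pc{\mathcal{P}}
\def\Oc{\mathcal{O}} \def\Pf{\mathfrak{P}}
\def\sC{\mathsf{C}} \def\sD{\mathsf{D}} \def\sS{\mathsf{S}}
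\def\sT{\mathsf{T}} \def\sO{\mathsf{O}}
\def\Hm{H^{\max}}
\newcommand{\ty}[1]{\mathbf{#1}}
\DeclareMathOperator{\Alt}{Alt} \DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal} \DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\nrd}{nrd} \DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL} \DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\SL}{SL} \DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp} \DeclareMathOperator{\ST}{ST}
\DeclareMathOperator{\SU}{SU} \DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\trd}{trd} \DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\USp}{USp}

\begin{document}

\title{Sato--Tate groups of curves of genus 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Fit\'e, Kedlaya and Sutherland have shown that the Sato--Tate group of an
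  abelian threefold over a number field belongs to a list of $410$ groups. We
  determine which of these occur for Jacobians of curves of genus $3$, and
  which occur for principally polarized threefolds. There are exactly $307$ of
  the former and $383$ of the latter. The curves are obtained by gluing along
  torsion subgroups, and the obstructions come from automorphisms whose
  existence is forced by the Galois action. We also show that five groups in
  the list occur for no abelian threefold, so that the number of Sato--Tate
  groups of abelian threefolds is $405$. As an application, we find sharp
  divisibility bounds for the degree of the endomorphism field of a curve of
  genus $3$.
\end{abstract}

\maketitle

\section*{Introduction}

The Sato--Tate group $\ST(A)$ of an abelian variety $A$ of dimension $g$ over a
number field is a compact subgroup of $\USp(2g)$, defined up to conjugacy,
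whose Haar measure is expected to govern the normalized Euler factors of $A$.
There are $3$ such groups for $g=1$ and $52$ for $g=2$, and each of them occurs
for the Jacobian of a curve \cite{fkrs}.

For $g=3$, most of the candidate groups force $A$ to be geometrically isogenous
to a product. To realize such a group by a curve, one has to glue the factors
along torsion subgroups without losing any of the Galois action on the
endomorphisms. This article determines exactly when that can be done.

\subsection*{Previous work}

Fit\'e, Kedlaya and Sutherland \cite{fks-preview, fks} give a list of $410$
groups that contains the Sato--Tate group of every abelian threefold. They ask
which of these groups occur for principally polarized threefolds and which
occur for Jacobians \cite[\S 1]{fks}. They expect obstructions in some cases,
but leave their existence unproved.

Many groups are known to occur for twists of curves with large automorphism
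groups \cite{fs16, acllm, fls}; the Fermat and Klein quartics account for $60$
of them \cite{fls}. Further Jacobians appear among the examples in \cite{fks}.
Hanselman, Schiavone and Sijsling \cite{hss}, continuing
\cite{frey-kani, hlp}, describe how to glue curves of genus $1$ and $2$ along
their $2$-torsion. They propose gluing as a way to turn the products that
realize a given Sato--Tate group into Jacobians, and we follow their
suggestion.

\subsection*{Results in this paper}

Let $\Jc \subset \Pc \subset \Ac$ be the sets of conjugacy classes of
Sato--Tate groups of, respectively, Jacobians of smooth curves of genus $3$,
principally polarized abelian threefolds, and all abelian threefolds, over
arbitrary number fields. In \cite{fks} the groups are divided into types
$\ty{A}, \dots, \ty{N}$ according to their identity component. Two types matter
most here. Type $\ty{L}$ means that $A_{\Qbar} \sim E \times E'^2$ for
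non-isogenous CM elliptic curves $E$ and $E'$. Type $\ty{N}$ means that
$A_{\Qbar} \sim E^3$ for a CM elliptic curve $E$.

\begin{MT}
  Exactly $307$ groups occur as Sato--Tate groups of curves of genus $3$ over
  number fields, exactly $383$ occur for principally polarized abelian
  threefolds, and exactly $405$ occur for abelian threefolds. They are
  distributed as follows.
  \[
    \begin{array}{l|cccc}
      & \Jc & \Pc & \Ac & \text{list in \cite{fks}} \\ \hline
      \text{type } \ty{L} & 92 & 122 & 122 & 122 \\
      \text{type } \ty{N} & 98 & 144 & 166 & 171 \\
      \text{all other types} & 117 & 117 & 117 & 117 \\ \hline
      \text{total} & 307 & 383 & 405 & 410
    \end{array}
  \]
  The groups of types $\ty{L}$ and $\ty{N}$ in each of the three sets are given
  explicitly by Theorems \ref{thm:L} and \ref{thm:N}.
\end{MT}

The number $405$ differs from \cite[Theorem 1.1]{fks}, which asserts that all
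$410$ groups occur. For five of them, the Galois action on the real
endomorphism algebra cannot come from an action on a rational one; see
Proposition \ref{prop:five} and the discussion after it. From \cite{fks} we use
only the list, as an upper bound. We do not control the number fields over
which the groups are realized.

\subsection*{Applications}

The component group of $\ST(A)$ is the Galois group of the \defi{endomorphism
field} of $A$, the smallest extension of the base field over which all
endomorphisms are defined. For abelian threefolds its degree divides $192$,
$336$ or $432$ \cite{fks}. For curves we obtain the following.

\begin{Cor}
  The degree of the endomorphism field of the Jacobian of a genus-$3$ curve
  over a number field divides $72$, $192$ or $336$, and each of these values is
  attained. In particular, the degree is never divisible by $27$.
\end{Cor}

The Main Theorem also limits what any gluing method can achieve. If the
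Sato--Tate group of $\Jac(X) \times \Jac(Y)$ lies outside $\Jc$, then no
quadratic twist of this product is isogenous to a Jacobian, whatever the degree
of the isogeny.

\subsection*{Outline}

Section \ref{sec:criteria} states the criteria and proves their necessity. In
types $\ty{L}$ and $\ty{N}$, a Galois element acts on the Tate module as the
product of a rational matrix and a central idele. The idele disappears from
certain commutators and squares, which are therefore automorphisms of the
polarized variety. These automorphisms confine any gluing to the primes $2$ and
$3$, where it can be analyzed by means of a quaternion algebra.

Section \ref{sec:small} constructs curves by gluing along $2$-torsion and
$3$-torsion. Section \ref{sec:large} treats the remaining groups by gluing
along $p^2$-torsion for large auxiliary primes $p$, and completes the proof.

\subsection*{Notations and conventions}

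Number fields are subfields of $\Qbar \subset \C$, and $\Gamma_k =
\Gal(\Qbar/k)$. For a polarized abelian threefold $A$ we put $\Lambda =
H_1(A(\C), \Z)$, $V = \Lambda \otimes \Q$ and $D = \End(A_{\Qbar}) \otimes \Q$,
and we write $\psi$ for the Riemann form. A subscript $p$ denotes completion,
so that $\Lambda_p$ is the Tate module. An elliptic subvariety of a principally
polarized $A$ \defi{splits off} if $\psi$ is unimodular on its lattice.

We write $\zeta_n = e^{2 \pi i/n}$ and $\omega = \zeta_3$. The quaternion,
binary tetrahedral and binary octahedral groups are $Q_8 \subset 2T \subset 2O
\subset \SU(2)$. Finite subgroups of $\mathrm{O}(3)$ are given in Schoenflies
notation, in a sans-serif font. In particular $\sC_i = \{\pm 1\}$ and $\sC_{3i}
= \sC_3 \times \sC_i$, and $\sS_4$ is cyclic of order $4$. Finally, $(a, b)$ is
the quaternion algebra over $\Q$ with anticommuting generators of squares $a$
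and $b$.

\section{Criteria for a group to occur}\label{sec:criteria}

Let $A$ be a polarized abelian threefold over a number field $k$, and let $H =
H(A)$ be the image of $\Gamma_k$ in $\Aut(D)$. By \cite{bk} and \cite[Theorem
2.16, Proposition 2.17]{fkrs}, $\ST(A)$ is a maximal compact subgroup of the
group of all $\gamma \in \Sp(V_{\C})$ that induce an element of $H$ on $D$, and
its component group is $H$. So $\ST(A)$ is unchanged by isogenies and quadratic
twists, and all its subgroups of finite index are obtained by base extension.
Once the type is given, we identify a Sato--Tate group with $H$.

\subsection{Passing to the algebraic closure}

Now let $A$ be a polarized abelian threefold over $\Qbar$. Let $\Gamma(A)$ be
the group of pairs $(\sigma, \varphi)$, where $\sigma \in \Gamma_{\Q}$ and
$\varphi : {}^{\sigma} A \to A$ is an isomorphism of polarized varieties. It
acts compatibly on $D$ and on all $\Lambda_p$. We write $\Hm(A)$ for its image
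in $\Aut(D)$. This is a variant of the twisting group of \cite{fs14}. If $A' =
V_{\R}/\Lambda'$ is polarized by a multiple of $\psi$, then the stabilizer of
$\prod_p \Lambda'_p$ in $\Gamma(A)$ is a subgroup of $\Gamma(A')$.

\begin{lemma}\label{lem:models}
  Every subgroup $H$ of $\Hm(A)$ is realized by a model of $A$ over a number
  field. If the polarization is principal and indecomposable, then $H \in \Jc$.
\end{lemma}

\begin{proof}
  Choose a model over a Galois number field $F$ over which all endomorphisms,
  and all isomorphisms between the conjugates of the polarized model, are
  defined. The finite group $\Gamma(A)/\Gamma_F$ acts semilinearly on $A_F$.
  Let $Q$ be the inverse image of $H$ in it. Embed $Q$ in some $\Sym(n)$, and
  take a $\Sym(n)$-extension $F'$ of $\Q$ that is disjoint from $F$. Then $Q$
  acts faithfully on $FF'$, and its action on $A_{FF'}$ is a descent datum. The
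  resulting model over $(FF')^Q$ realizes $H$.

  A geometrically indecomposable principally polarized threefold over a number
  field is a quadratic twist of the Jacobian of a smooth curve over the same
  field \cite{oort-ueno, serre-app}. This gives the second statement.
\end{proof}

\begin{lemma}\label{lem:indec}
  Let $A$ be principally polarized, let $H \subset \Hm(A)$, and let $E$ be an
  $H$-stable elliptic subvariety with complement $S$. Suppose that $\Hom(E, S)
  = 0$, or that $A \sim E^3$ and $H$ contains an element acting as $\diag(1, z,
  z)$ on the tangent space of $E \times S$, with $z \neq 1$. If $A$ is
  decomposable, then some $H$-stable elliptic subvariety splits off.
\end{lemma}

\begin{proof}
  The decomposition into indecomposable factors is unique, so $H$ permutes the
  elliptic factors, of which there are one or three. We need only consider a
  transitive action on three factors. This is impossible if $\Hom(E, S) = 0$.
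  In the other case the elements $\diag(1, z, z)$ form an abelian normal
  subgroup of $H$, whose image in $\Sym(3)$ must lie in $\Alt(3)$. A matrix
  that permutes three independent lines cyclically has distinct eigenvalues, so
  this image is trivial. The three factors are then eigenlines of $\diag(1, z,
  z)$. One of them is therefore $E$, which contradicts transitivity.
\end{proof}

In type $\ty{N}$ we have $D = \End_M(V)$, where $V$ is a positive definite
Hermitian space of dimension $3$ over an imaginary quadratic field $M$.

\begin{lemma}\label{lem:cm}
  Let $A$ be of type $\ty{N}$, and let $f$ be a linear or antilinear similitude
  of $V$. Suppose that for every $p$ there is an $s_p \in M_p^*$ with $s_p f
  \Lambda_p = \Lambda_p$. Then conjugation by $f$ belongs to $\Hm(A)$.
\end{lemma}

\begin{proof}
  Let $s$ be the idele $(s_p)$. The main theorem of complex multiplication
  \cite[\S 18]{shimura} gives a $\sigma \in \Gamma_M$ and an isomorphism
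  ${}^{\sigma} A \cong V_{\R}/s\Lambda$ under which $\sigma$ acts on torsion
  points as multiplication by $s$, and under which the polarization becomes a
  positive multiple of $\psi$. As $s$ is central, this isomorphism is
  compatible with $D$. If $f$ is linear, then composing with $f$ gives an
  isomorphism ${}^{\sigma} A \to A$. It respects the polarizations, since they
  are proportional and have the same degree. If $f$ is antilinear, then it
  identifies the complex conjugate of $A$ with $V_{\R}/f\Lambda$, and we apply
  the main theorem to that variety.
\end{proof}

\subsection{Interpretation in terms of point groups}\label{subsec:groups}

Let $H$ be of type $\ty{L}$ or $\ty{N}$, and let $H_0$ be the subgroup that
acts trivially on the center of $D$. Every $h \in H$ is induced by an isometry
$\tilde{h}$ of $V_{\R} = \C^3$. On each isotypic component this isometry is
linear or antilinear, and unique up to a scalar.

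\begin{definition}
  The \defi{rigid part} $R \subset \SU(3)$ of $H$ is the group generated by the
  commutators $[\tilde{h}_1, \tilde{h}_2]$ with $h_1, h_2 \in H_0$, and by the
  squares $\tilde{h}^2$ with $\tilde{h}$ antilinear on all of $\C^3$.
\end{definition}

These generators do not depend on the choice of lifts. Let $\Un^{\pm}(n)$ be
the group of unitary and antiunitary maps of $\C^n$, and let $J$ be an
antiunitary map of $\C^2$ that commutes with $\SU(2)$, so that $J^2 = -1$.
Every element of $\Un^{\pm}(2)$ has the form $zq$ or $zqJ$, with $z \in \Un(1)$
and $q \in \SU(2)$. Put $\eps = 1$ or $\eps = -1$ accordingly, and let $\pi \in
\SO(3)$ be the image of $q$. The product $\eps \pi$ identifies
$\Un^{\pm}(2)/\Un(1)$ with $\mathrm{O}(3)$.

If $H$ preserves a decomposition $\C \oplus \C^2$, then we call its image $P
\subset \mathrm{O}(3)$ its \defi{point group}. In this case $R \subset \SU(2)$
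is generated by elements of the form $[q_1, q_2]$ and $-q^2$. For the square of
a CM elliptic curve, $\eps\pi$ is the action on the complement of the
polarization in the N\'eron--Severi lattice. The point groups that occur are
thus the $32$ crystallographic ones, which correspond to the $32$ groups in
\cite{fkrs} with identity component $\Un(1)$.

\subsubsection*{Type $\ty{L}$}

Let $\eta$ be the character of $H$ given by its action on the CM field of $E$.
Then $(\eta, \eps\pi)$ embeds $H$ in $C_2 \times P$. For a given $P$, either $H
= C_2 \times P$, or $H \cong P$ and $\eta$ is a character of $P$, taken up to
the normalizer of $P$. This gives the $122$ groups of type $\ty{L}$.

If $3$ divides $\#P$, there are two cases. We call $P$ \defi{cubic} if it
contains $\sT$. Then $\pi(H) \subset \sO \cong \Sym(4)$, and we have the
character $\sgn \circ \pi$. Otherwise $P$ has a unique axis of order $3$, and
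we call it \defi{axial}. We then put $\delta(h) = 1$ if $\pi(h)$ fixes this
axis and $\delta(h) = -1$ if $\pi(h)$ reverses it. Note that $\delta = \eps$ if
and only if $P \subset \sC_{6v}$.

\begin{theorem}\label{thm:L}
  Every group $H$ of type $\ty{L}$ belongs to $\Pc$. It belongs to $\Jc$ if and
  only if one of the following holds:
  \begin{enumerate}
    \item $H$ is a $2$-group;
    \item $P$ is cubic and $\eta = \sgn \circ \pi$;
    \item $P$ is axial, and $P \subset \sC_{6v}$ or $P \subset \sD_{3h}$ or
      $\eta = \delta$.
  \end{enumerate}
\end{theorem}

\subsubsection*{Type $\ty{N}$}

Here $H$ is a finite subgroup of $\Un^{\pm}(3)/\Un(1)$, up to conjugacy. Let
$c$ be complex conjugation, let $\TT$ be the diagonal torus modulo scalars, and
let $\TT_0 = \langle \diag(1, \omega, \omega^2) \rangle$. We arrange the $171$
groups in the list of \cite{fks} into three families.

\smallskip
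\noindent (N1) \emph{The $44$ groups with $R = 1$.} Here $H = H_0$ or $H = H_0
\rtimes \langle c \rangle$. The group $H_0$ is one of the $22$ classes of
subgroups of $\TT[4]$, of $\TT[6]$, and of the cyclic groups generated by
\begin{equation}\label{eq:cyclic}
  (1, \zeta_7, \zeta_7^3), \quad (1, \zeta_8, \zeta_8^5), \quad
  (1, \zeta_8, \zeta_8^3), \quad (1, \zeta_{12}, \zeta_{12}^5), \quad
  (1, \zeta_{12}, \zeta_{12}^7).
\end{equation}

\noindent (N2) \emph{The $87$ groups with $R \neq 1$ that preserve a line.}
These are enumerated below.

\smallskip
\noindent (N3) \emph{The $40$ groups for which $H_0$ is irreducible.}
\begin{itemize}
  \item There are $29$ monomial groups $T \rtimes W$. Here $T$ is one of
    $\TT[2]$, $\TT[4]$, $\TT_0$, $\TT_0 \times \TT[2]$, $\TT[3]$, $\TT[6]$, and
    $W$ is one of the five subgroups of $\Sym(3) \times \langle c \rangle$ that
    contain $\Alt(3)$. For $T = \TT_0$, two of the five resulting groups are
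    conjugate.
  \item There are $4$ subgroups of $\PGL_2(\F_7)$, with $H_0 = C_7 \rtimes C_3$
    or $H_0 = \PSL_2(\F_7)$.
  \item There are $7$ \defi{Hessian groups} $\F_3^2 \rtimes W$. Here $\F_3^2 =
    \TT_0 \times \Alt(3)$, and $W \subset \GL_2(\F_3)$ contains an element of
    order $4$.
\end{itemize}

A group in (N2) preserves exactly one line, namely the fixed line of $R$.
Normalizing all lifts so that they fix a vector on this line embeds $H$ in
$\Un^{\pm}(2)$. Conjugation by scalars shows that $H$ is determined by $P$ and
by $H_0 \subset \Un(2)$, while $R$ depends only on $P$. Let $\mu_r$ be the
group of scalars in $H_0$.

If $r$ is even, then there is a character $\chi : P \cap \SO(3) \to
\Un(1)/\mu_{r/2}$ such that $H_0$ consists of the elements $zq$ with $z^2 \in
\chi(\pi(q))$. The only group-theoretic constraint is that $R \subset H_0$,
which says that $\chi$ is trivial on $\pi(R)$. It follows that $\chi$ has order
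$1$, $2$ or $3$, and we denote $H$ accordingly by
\[
  (P, r), \qquad (P, r'), \qquad (P, r'') .
\]
If $r$ is odd, then $R$ has order $3$ and $H_0$ is $\mu_r \times C_3$ or $\mu_r
\times \Sym(3)$. We then write $(P, r)$ for $H$.

The traces of $H_0$ must lie in one imaginary quadratic field, so $r \in \{1,
2, 3, 4, 6\}$. A lift $zq$ of a rotation of order $4$ has trace $\pm z
\sqrt{2}$. So $\chi$ is non-trivial on such a rotation, and only $2'$ and $4'$
can occur. Likewise the trace $\pm z \sqrt{3}$ at a rotation of order $6$
leaves only $2'$ and $6'$. The trace $\pm z$ at a rotation of order $3$ shows
that $r''$ occurs only for $r = 2$. In each case the admissible characters of a
given order are conjugate under the normalizer of $P$. This gives the entries
of Table \ref{tab:N}.

\begin{table}[ht]
  \[
  \begin{array}{l|c|l|l|l|l}
    P & R & \Jc & \Pc \setminus \Jc & \Ac \setminus \Pc & \text{not in } \Ac \\ \hline
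    \sC_i & C_2 & 2, 4 & 6 & & \\
    \sC_{2h} & C_2 & 2, 2', 4, 4' & 6, 6' & & \\
    \sD_2 & C_2 & 2, 2', 4, 4' & 6' & 6 & \\
    \sD_{2h} & C_2 & 2, 2', 4, 4' & 6' & & 6 \\ \hline
    \sS_4 & C_4 & 2, 4 & & 6 & \\
    \sD_{2d} & C_4 & 2, 2', 4, 4' & & 6 & 6' \\
    \sC_{4h}, \sD_4, \sD_{4h} & C_4 & 2', 4' & & & \\ \hline
    \sC_{3h} & C_3 & 1, 2, 3, 4 & 6 & & \\
    \sD_3 & C_3 & 1, 2, 2', 3, 4 & 6, 6' & 4' & \\
    \sD_{3h} & C_3 & 1, 2, 2', 3, 4 & 6, 6' & & 4' \\ \hline
    \sC_{3i} & C_6 & & 2, 6 & 4 & \\
    \sD_{3d} & C_6 & & 2, 2', 6, 6' & 4' & 4 \\
    \sC_{6h}, \sD_6, \sD_{6h} & C_6 & & 2', 6' & & \\ \hline
    \sT, \sT_d & Q_8 & & 2 & 2'', 4, 6 & \\
    \sT_h & 2T & & 2 & 4 & 6 \\
    \sO, \sO_h & 2T & & 2' & 4' & \\ \hline
    \text{number of groups} & & 40 & 27 & 15 & 5
  \end{array}
  \]
  \caption{The groups in the family (N2).}\label{tab:N}
\end{table}

\begin{theorem}\label{thm:N}
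  Let $H$ be a group of type $\ty{N}$.
  \begin{enumerate}
    \item If $H$ is in \textup{(N1)}, then $H \in \Jc$.
    \item If $H$ is in \textup{(N2)}, then its membership of $\Jc$, $\Pc$ and
      $\Ac$ is given by Table \ref{tab:N}.
    \item If $H$ is in \textup{(N3)}, then $H \in \Ac$. It belongs to $\Pc$ if
      and only if it is not Hessian, and to $\Jc$ if and only if $9 \nmid \#H$.
  \end{enumerate}
\end{theorem}

The rest of this section proves the negative assertions of Theorems \ref{thm:L}
and \ref{thm:N}. We fix a polarized threefold $A$ of type $\ty{L}$ or $\ty{N}$
over a number field $k$, and put $H = H(A)$.

\subsection{Rationality criteria}

\begin{lemma}\label{lem:rigid}
  The group $R$ consists of automorphisms of the polarized variety $A_{\Qbar}$.
\end{lemma}

\begin{proof}
  Let $\sigma \in \Gamma_k$. By the Skolem--Noether theorem, its action on $D$
  is induced by some $f \in \GL(V)$. On the adelic Tate module we then have
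  $\sigma = sf$, where $s$ is an idele of the center of $D$. Since $\sigma$
  commutes with the Rosati involution, $f$ scales the Hermitian norm on each
  isotypic component by a positive rational number $m$. The Weil pairing gives
  $s \bar{s} m = \pm \kappa(\sigma)$, where $\kappa$ is the cyclotomic
  character and the sign is negative where $f$ is antilinear.

  If $\sigma_1$ and $\sigma_2$ map to $H_0$, then $[f_1, f_2] = [\sigma_1,
  \sigma_2]$. If $f$ is antilinear everywhere, then $\sigma^2 = s \bar{s} f^2$,
  so that $f^2/m = -\sigma^2/\kappa(\sigma)$. The generators of $R$ are thus
  rational unitary maps that preserve every $\Lambda_p$. Hence they preserve
  $\Lambda$.
\end{proof}

Suppose that $H$ is of type $\ty{L}$ or in (N2). Then there is a Galois stable
decomposition $V = V_E \perp V_S$ that comes from an elliptic subvariety $E$
and its complement $S$. For (N2), the space $V_E$ is the fixed space of $R$.
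The space $V_S$ is a Hermitian plane over $M = \Q(\sqrt{-d})$, with $d$
squarefree.

We use the standard description of such a plane by a definite quaternion
algebra, namely $B = (-d, -\det V_S) = M \oplus Mj$. There is an identification
$V_S = B$ under which $M$ acts on the right, the Hermitian norm is a multiple
of $\nrd$, and
\begin{equation}\label{eq:psi}
  \psi(x, y) = \trd(x a \bar{y}) \qquad \text{for some } a \in \Q^* \sqrt{-d} .
\end{equation}
The linear and antilinear similitudes of $V_S$ are the maps
\begin{equation}\label{eq:gxs}
  x \mapsto gxs, \qquad g \in B^*, \quad s \in M^* \cup M^* j .
\end{equation}
For such a map $\pi$ is conjugation by $g$, and $\psi$ is multiplied by $\eps
\nrd(g) \nrd(s)$. The group $R$ acts by left multiplications. An element of
$\Gamma_k$ acts on $V_{S,p}$ by a map \eqref{eq:gxs} with $g \in B^*$ and $s
\in M_p^* \cup M_p^* j$.

\begin{lemma}\label{lem:B}
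  Let $H$ be in \textup{(N2)}.
  \begin{enumerate}
    \item If $H$ contains an antilinear element for which $\pi$ has order $1$,
      $4$ or $6$, then $B$ is isomorphic to $(-d, -1)$, $(-d, -2)$ or $(-d,
      -3)$, respectively.
    \item If $H$ contains $(\sD_2, 6)$, $(\sD_2, 6')$, $(\sD_3, 4)$ or $(\sD_3,
      4')$, then $B$ is isomorphic to $(-1, -1)$, $(-1, -3)$, $(-3, -1)$ or
      $(-3, -2)$, respectively.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Scale the maps $f$ in the previous proof so that they fix a chosen non-zero
  vector of $V_E$. They then become isometries. So $H \subset \Un^{\pm}(2)$
  acts on the rational space $V_S$ by maps \eqref{eq:gxs} with $\nrd(g) \nrd(s)
  = 1$.

  If $s \in M^* j$, then $B \cong (-d, -\nrd(s)) \cong (-d, -\nrd(g))$. For a
  rotation of order $1$, $4$ or $6$ the ratio $\trd(g)^2/\nrd(g)$ is $4$, $2$
  or $3$. This proves (i).

  If $s \in M^*$, then \eqref{eq:gxs} has determinant $s/\bar{s}$. When this is
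  $1$, $-1$ or $\pm i$, the class of $\nrd(g)$ modulo squares is therefore $1$,
  $d$ or $2$. Each group in (ii) contains an element $u \in \SU(2)$, of order
  $4$, $4$, $3$, $3$ respectively. It also contains a lift of a perpendicular
  half-turn, of determinant $1$, $-1$, $1$, $i$ respectively. The corresponding
  $g$ has square $-\nrd(g)$ and acts on $\Q(u)$ by the non-trivial
  automorphism. Since $d = 3$ when $r = 6$, this proves (ii).
\end{proof}

We will repeatedly use that $(-1, -1) \cong (-3, -2)$ has discriminant $2$,
whereas $(-1, -3)$ has discriminant $3$.

\begin{proposition}\label{prop:five}
  The groups $(\sD_{2h}, 6)$, $(\sD_{2d}, 6')$, $(\sD_{3d}, 4)$, $(\sD_{3h},
  4')$ and $(\sT_h, 6)$ do not belong to $\Ac$.
\end{proposition}

\begin{proof}
  We have $d = 3$ if $r = 6$ and $d = 1$ if $r = 4$. For the first four groups,
  Lemma \ref{lem:B}(i) says that $B$ has discriminant $3$, $2$, $2$, $3$,
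  while Lemma \ref{lem:B}(ii) says that it has discriminant $2$, $3$, $3$, $2$.
  The fifth group contains the first.
\end{proof}

\begin{example}
  The obstruction is a Schur index, and it can be checked directly. The group
  $(\sD_{3d}, 4)$ is generated by the scalar $i$, the real rotation matrix $u$
  of order $3$, the matrix $v = \diag(i, -i)$, and $J$. Its action on $\C^2 =
  \R^4$ would be the Galois action on $\Hom(E_{\Qbar}, S_{\Qbar}) \otimes \R$,
  so it would be defined over $\Q$. Now $i$ and $J$ generate the algebra $(-1,
  -1)$. They commute with $u - u^2$ and $v$, which generate $(-3, -1)$. The
  tensor product of these algebras has dimension $16$ and is not split. It
  therefore cannot act on $\Q^4$.
\end{example}

\begin{remark}
  The five groups do satisfy the Sato--Tate axioms on which the list in
  \cite{fks} is based. Indeed, their subgroups $H_0$ occur, and on each
  remaining component the characteristic polynomial is constant and integral.
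  We have not re-examined the individual examples in \cite{fks}. We note,
  however, that the two constructions with denominators in \cite[\S
  2.3]{fks-preview}, over $\Q(\omega)$ with $m = 2$ and over $\Q(i)$ with $m =
  3$, let $\Gal(M/\Q)$ act by $g \mapsto \diag(m, 1)^{-1} \bar{g} \diag(m, 1)$.
  This map is not an involution. Restrictions on $M$ for abelian surfaces were
  studied by Fit\'e and Guitart \cite{fg}.
\end{remark}

\subsection{Obstructions to a principal polarization}

Suppose from now on that the polarization is principal.

\begin{proposition}\label{prop:heis}
  If $H$ is in \textup{(N3)} and $9 \mid \#H$, then $A_{\Qbar}$ is a polarized
  product of three elliptic curves, and $H$ is not Hessian.
\end{proposition}

\begin{proof}
  The group $H_0$ contains $\TT_0 \times \Alt(3)$. Lifts of its two generators
  have the scalar $\omega^{\pm 1}$ as their commutator. By Lemma
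  \ref{lem:rigid}, $\Lambda$ is a positive definite unimodular Hermitian
  $\Z[\omega]$-lattice of rank $3$. Such a lattice has an orthonormal basis
  \cite{feit}, which gives the product decomposition.

  The group $H$ permutes the three factors. The subgroup of $\F_3^2$ that fixes
  each of them has order $3$ and is normal in $H$. But an element of order $4$
  in $\GL_2(\F_3)$ fixes no line.
\end{proof}

Return to the case where $H$ is of type $\ty{L}$ or in (N2). Put $\Lambda_E =
\Lambda \cap V_E$ and $\Lambda_S = \Lambda \cap V_S$, and write ${}^{\#}$ for
the dual with respect to $\psi$. As $\Lambda$ is self-dual, the two projections
give isomorphisms
\begin{equation}\label{eq:glue}
  \Delta := \Lambda/(\Lambda_E \oplus \Lambda_S) \cong \Lambda_S^{\#}/\Lambda_S
  \cong \Lambda_E^{\#}/\Lambda_E = E[n]
\end{equation}
for some $n \ge 1$. Their $p$-parts are equivariant for all similitudes of
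$\Lambda_p$ that preserve $V_{E,p}$. If $A$ is a Jacobian, then $n > 1$.

An element of $R$ of order $m > 1$ acts trivially on $E[n]$, and on $V_S$ it is
a root of the cyclotomic polynomial $\Phi_m$. Hence $n$ divides $\Phi_m(1)$,
that is,
\begin{equation}\label{eq:n}
  n \mid 2 \ \text{ if } m = 2, 4; \qquad n \mid 3 \ \text{ if } m = 3; \qquad
  n = 1 \ \text{ if } m = 6 .
\end{equation}

\begin{lemma}\label{lem:tame}
  Let $H$ be in \textup{(N2)}, and let $h \in H_0 \subset \Un(2)$ have order
  prime to $p$. Then $s \cdot (1 \oplus h)$ preserves $\Lambda_p$ for some root
  of unity $s \in M_p$ of order prime to $p$. If $p$ ramifies in $M$, then $1
  \oplus h$ preserves $\Lambda_p$.
\end{lemma}

\begin{proof}
  A Galois element above $h$ acts as $s_0 \cdot (1 \oplus h)$ with $s_0$ a
  unit. Its powers with exponent $p^{m!}$ converge to $s \cdot (1 \oplus h)$,
  where $s$ is the Teichm\"uller representative of $s_0$. If $p$ ramifies, then
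  $s \in \Z_p^*$.
\end{proof}

When $B^*$ contains $Q_8$, let $\Oc = \Z[2T] \subset B$ be the Hurwitz order,
and let $\Pf$ be the maximal ideal of $\Oc_2$. For odd $p$ we have $\Oc_p =
\Z_p[Q_8] \cong \mathrm{M}_2(\Z_p)$.

\begin{lemma}\label{lem:hurwitz}
  Suppose that $\Lambda_{S,p}$ is a left $\Oc_p$-module.
  \begin{enumerate}
    \item If $p$ is odd and $p \nmid n$, then $p \nmid d$.
    \item If $p = 2$, then $d$ is even if $n$ is odd, and $d$ is odd if $n = 2$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Note that $\nrd(a) \in d \, \Q^{*2}$. For odd $p$ we can write $\Lambda_{S,p}
  = \Oc_p x$. By \eqref{eq:psi} this lattice is self-dual only if $x a \bar{x}$
  is a unit, and then $v_p(\nrd(a))$ is even. For $p = 2$ we have
  $\Lambda_{S,2} = \Pf^e$ for some $e$. Its dual is $\Pf^{-e-1-v}$, where $v =
  v_2(\nrd(a))$. The index of the former in the latter is $4^{2e+1+v}$, which
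  gives (ii).
\end{proof}

Now let $u \in R$ have order $3$ or $4$, and put $F = \Q(u) \subset B$. Write
$B = F \oplus F j'$, with $j'^2 = -b$. Let $\phi(x, y)$ be the $F$-component of
$x a \bar{y}$. This is a skew-Hermitian form on the left $F$-vector space
$V_S$, and $\psi = \operatorname{Tr}_{F/\Q} \circ \phi$.

\begin{lemma}\label{lem:split}
  We have $B \cong (-3, -d)$ if $u$ has order $3$, and $B \cong (-1, -d)$ if
  $u$ has order $4$.
\end{lemma}

\begin{proof}
  Write $a = a_0 + a_1 j'$. The Gram matrix of $\phi$ in the basis $1, j'$ is
  \[
    \begin{pmatrix} a_0 & b a_1 \\ -b \bar{a}_1 & -b a_0 \end{pmatrix},
  \]
  and its determinant is $b \nrd(a) > 0$. Exactly one prime ramifies in $F$. At
  all other primes, the $\Z[u]$-lattice $\Lambda_S$ is self-dual by
  \eqref{eq:n}, so the determinant is a local norm from $F$. By the product
  formula and the Hasse norm theorem, $bd$ is a global norm. We may therefore
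  replace $b$ by $d$.
\end{proof}

\begin{proposition}\label{prop:notP}
  No group in the column $\Ac \setminus \Pc$ of Table \ref{tab:N} belongs to
  $\Pc$.
\end{proposition}

\begin{proof}
  For $(\sS_4, 6)$, $(\sC_{3i}, 4)$, $(\sD_3, 4')$ and $(\sD_{3d}, 4')$, the
  algebra $B$ has discriminant $2$ by Lemma \ref{lem:B} and discriminant $3$ by
  Lemma \ref{lem:split}.

  For $(\sD_2, 6)$, $(\sD_{2d}, 6)$ and the cubic entries $2''$ and $6$, we have
  $d = 3$ and $Q_8 \subset H_0$. By Lemma \ref{lem:tame} the group $Q_8$
  preserves $\Lambda_{S,3}$, and $n \mid 2$ by \eqref{eq:n}. This contradicts
  Lemma \ref{lem:hurwitz}(i).

  For the cubic entries $4$ and $4'$, we have $d = 1$ and $2T \subset H_0$. The
  group $2T$ is generated by its elements of order $3$, so it preserves
  $\Lambda_2$ by Lemma \ref{lem:tame}. Such an element acts trivially on
  $\Delta_2$ and is a root of $\Phi_3$ on $V_S$, so $n$ is odd. This
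  contradicts Lemma \ref{lem:hurwitz}(ii).
\end{proof}

\subsection{Obstructions to gluing}

\begin{lemma}\label{lem:cubic}
  Suppose that $P$ is cubic and $n > 1$. Then $H$ is of type $\ty{L}$, and
  $\eta = \sgn \circ \pi$.
\end{lemma}

\begin{proof}
  The group $H_0$ contains all elements of order $3$ of $H$. Hence $\pi(H_0)
  \supset \sT$, so $Q_8 \subset R$ and $n = 2$. Put $L = \Lambda_{S,2}^{\#}$.
  The maximal ideal of the order $\Z_2[Q_8] \subset \Oc_2$ equals $\Pf$. It
  kills $\Delta$, because $Q_8$ acts trivially there. So we have
  \[
    \Pf L \subset \Lambda_{S,2} \subset L \subset \Oc_2 L .
  \]
  Both $[\Oc_2 L : \Pf L]$ and $[L : \Lambda_{S,2}]$ equal $4$. Hence $L =
  \Pf^e$ and $\Lambda_{S,2} = \Pf^{e+1}$ for some $e$. Lemma \ref{lem:hurwitz}
  now applies at every prime and gives $d = 1$.

  Let $G = B_2^*/\Q_2^*(1 + \Pf) \cong \Sym(3)$. The three non-zero elements of
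  $\Delta = \Pf^e/\Pf^{e+1}$ form a coset of $\Alt(3)$ in $G$. As $M_2$ is
  ramified, the image of $M_2^*$ is a subgroup $C$ of order $2$. The image of
  $j$ normalizes $C$ and so lies in $C$. Identify our coset with $G/C$. A map
  \eqref{eq:gxs} then acts on it as left multiplication by $g$. The octahedral
  group $\sO \subset B^*/\Q^*$ surjects onto $G$. Thus $\Gamma_k$ permutes the
  non-zero points of $E[2]$ through $\pi$ followed by the surjection $\Sym(4)
  \to \Sym(3)$.

  Let $\Oc_E = \End(E_{\Qbar})$, so that $E[2]$ is free of rank $1$ over
  $\Oc_E/2\Oc_E$. We have found an $\Oc_E$-linear automorphism of $E[2]$ of
  order $3$, so $\Oc_E/2\Oc_E = \F_4$. This excludes $\Oc_E \subset \Q(i)$, and
  with it type $\ty{N}$. Finally, linear automorphisms of $\F_4$ are even
  permutations and antilinear ones are odd. Hence $\eta = \sgn \circ \pi$.
\end{proof}

\begin{proposition}\label{prop:notJ}
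  No group in the column $\Pc \setminus \Jc$ of Table \ref{tab:N} belongs to
  $\Jc$.
\end{proposition}

\begin{proof}
  We show that $n = 1$. This follows from \eqref{eq:n} if $R = C_6$, and from
  Lemma \ref{lem:cubic} if $P$ is cubic. In the remaining cases $r = 6$ and $M
  = \Q(\omega)$.

  If $R = C_3$, then $n \mid 3$. By Lemma \ref{lem:tame} the map $\diag(1, -1,
  -1)$ preserves $\Lambda_3$. It acts on $\Delta$ both as $1$ and as $-1$, so
  $n = 1$.

  If $R = C_2$, then $n \mid 2$, and $B$ has discriminant $3$ by Lemma
  \ref{lem:B}. Suppose that $n = 2$. By Lemma \ref{lem:tame} there is an $s \in
  \mu_3$ such that $\diag(s, s\omega, s\omega)$ preserves $\Lambda_2$. If
  $s\omega = 1$, this map would act trivially on $\Lambda_S^{\#}/\Lambda_S$ but
  not on $E[2]$. So $s\omega \neq 1$, and $\Lambda_{S,2}$ is a
  $\Z_2[\omega]$-lattice of colength $1$ in its dual. Its Hermitian determinant
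  then has odd valuation. As $2$ is inert in $M$, the algebra $B$ ramifies at
  $2$, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:notL}
  A group of type $\ty{L}$ in $\Jc$ satisfies one of the conditions of Theorem
  \ref{thm:L}.
\end{proposition}

\begin{proof}
  By Lemma \ref{lem:cubic} we may assume that $P$ is axial. Suppose that
  $\delta \neq \eps$ and $\delta \neq \eta$. We must show that $P \subset
  \sD_{3h}$.

  We first find an element $u \in R$ of order $3$. Let $h_0 \in H_0$ have order
  $3$. If $\delta$ is non-trivial on $H_0$, then a commutator with
  $\tilde{h}_0$ has order $3$. Otherwise $\delta \in \{1, \eps\eta\}$, and our
  assumptions show that $\eps$ and $\eta$ are both non-trivial. So there is an
  $h$ with $\eps(h) = \eta(h) = -1$, and then $\delta(h) = 1$. One of the
  rotations $\pi(h)$ and $\pi(hh_0)$ has order divisible by $3$, and so does
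  the corresponding element $-q^2$ of $R$.

  By \eqref{eq:n} we now have $n = 3$. The group $\Delta$ has order $9$ and is
  killed by $1 - u$, so $\Lambda_S^{\#} = (1 - u)^{-1} \Lambda_S$. As $1 - u$
  generates the different of $F$, the form $\phi$ is unimodular on $\Lambda_S$.
  Its reduction modulo $1 - u$ is a non-degenerate alternating form on
  $\F_3^2$.

  Consider a Galois element with $\delta = 1$. It acts on $\Lambda_{S,3}$ by a
  map \eqref{eq:gxs} with $g \in F^*$. This map is $F$-linear with determinant
  $g^2 \nrd(s)$, and it multiplies $\phi$ by $\eps g \bar{g} \nrd(s)$. On an
  alternating plane the determinant equals the multiplier, so
  \[
    g/\bar{g} \equiv \eps \pmod{1 - u} .
  \]
  The sixth root of unity $g/\bar{g}$ describes the rotation $\pi$. The
  congruence says that $\eps g/\bar{g} \in \mu_3$, that is, $\eps\pi \in
  \sC_{3h}$. The kernel of $\delta$ on $P$ is thus $\sC_3$ or $\sC_{3h}$. So
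  $P$ is one of $\sC_3$, $\sC_{3h}$, $\sD_3$, $\sC_{3v}$, $\sD_{3h}$.
\end{proof}

\section{Gluing via $2$-torsion and $3$-torsion}\label{sec:small}

We turn to existence. It suffices to treat the groups that are maximal in
$\Jc$, $\Pc$ or $\Ac$. Outside types $\ty{L}$ and $\ty{N}$, the list in
\cite{fks} has the following $19$ maximal groups. We use the names of
\cite{fkrs} for subgroups of $\USp(4)$, and write $N$ for the normalizer of
$\Un(1)$ in $\SU(2)$.
\begin{equation}\label{eq:max}
  \begin{array}{ll@{\qquad}ll}
    \ty{A} & \USp(6) & \ty{G} & \SU(2) \times F_{ac}, \ \SU(2) \times F_{a,b} \\
    \ty{B} & \Un(3).C_2 & \ty{H} & N \times F_{ac}, \ N \times F_{a,b}, \ \Un(1)^3.C_6 \\
    \ty{C} & \SU(2) \times \USp(4) & \ty{I} & \SU(2) \times J(E_4), \ \SU(2) \times J(E_6) \\
    \ty{D} & N \times \USp(4) & \ty{J} & N \times J(E_4), \ N \times J(E_6) \\
    \ty{E} & \SU(2) \wr \Sym(3) & \ty{K} & \SU(2) \times J(O), \ \SU(2) \times J(D_6) \\
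    \ty{F} & N \times (\SU(2) \wr C_2) & \ty{M} & H = \sO, \ H = \sD_6
  \end{array}
\end{equation}

\subsection{Examples that need no gluing}

\begin{example}\label{ex:easy}
  Outside a thin set, specializing an abelian variety over $\Q(t_1, \dots,
  t_m)$ preserves its geometric endomorphism algebra and the Galois action on
  it \cite{noot}. So a general plane quartic and a general Picard curve over
  $\Q$ realize the groups $\ty{A}$ and $\ty{B}$ in \eqref{eq:max}. Next
  consider
  \[
    x^4 + y^4 + z^4 + t_1 y^2 z^2 + t_2 z^2 x^2 + t_3 x^2 y^2 = 0 .
  \]
  Its Jacobian is isogenous to a product of three elliptic curves whose
  $j$-invariants are independent functions of the $t_i$ \cite{hlp}. If the
  $t_i$ are the roots of a general cubic over $\Q$, then $\Hm$ permutes these
  curves through $\Sym(3)$. This realizes the group $\ty{E}$. If $t_1 = t_2 =
  t_3$ is general, then the automorphisms of the curve give the group $\sO$ of
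  type $\ty{M}$. Finally, $y^2 = x^7 + 1$ has a simple Jacobian with CM by
  $\Q(\zeta_7)$, and over $\Q$ it realizes $\Un(1)^3.C_6$.
\end{example}

\begin{example}\label{ex:fermat}
  The automorphisms of the Fermat quartic and complex conjugation generate
  $\TT[4] \rtimes (\Sym(3) \times \langle c \rangle)$. For the Klein quartic
  one obtains $\PGL_2(\F_7)$. So both groups are in $\Jc$, as was shown in
  \cite{fls}. In the same way, the cube of the elliptic curve with $j = 0$
  shows that $\TT[6] \rtimes (\Sym(3) \times \langle c \rangle)$ is in $\Pc$.
  The stabilizers of a coordinate line in the two monomial groups are
  $(\sD_{4h}, 4')$ and $(\sD_{6h}, 6')$.
\end{example}

\begin{example}\label{ex:lattices}
  A finite group of linear and antilinear isometries of a definite Hermitian
  space $M^3$ preserves a lattice. By Lemma \ref{lem:cm}, its image modulo
  scalars is in $\Ac$. This applies to the full Hessian group. It is generated
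  by $c$, the monomial matrices with entries in $\mu_3$, and the matrix
  $(\omega^{lm}/\sqrt{-3})_{l,m}$.

  Let $\mathbf{i}, \mathbf{j}, \mathbf{k}$ be the usual quaternions. Let $M$ be
  generated by $\mathbf{i}$, by $\mathbf{i} + \mathbf{j}$, or by $\mathbf{i} +
  \mathbf{j} + \mathbf{k}$. Consider the maps $x \mapsto gxs$ with $g, s \in
  2O$, where $gs \in 2T$ and $s$ normalizes $M$. They preserve the Hurwitz
  order $\Oc$, and they form the groups
  \[
    (\sO_h, 4'), \qquad (\sO_h, 2'), \qquad (\sT_d, 6),
  \]
  respectively. Letting them act on a further summand $M$ through $\langle c
  \rangle$ shows that all three are in $\Ac$. In the second case $\Oc$ is
  self-dual for \eqref{eq:psi} with $a = \pm(\mathbf{i} + \mathbf{j})/2$, so
  $(\sO_h, 2') \in \Pc$.
\end{example}

\begin{example}\label{ex:prod}
  The Jacobians of $y^2 = x^5 - x$ and $y^2 = x^6 + 1$ are isogenous to squares
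  of elliptic curves with CM by $\Q(\sqrt{-2})$ and $\Q(\omega)$. The
  automorphisms of these curves act through $\sO$ and $\sD_6$ \cite{fs14}. Take
  the product of either Jacobian with $y^2 = x^3 - x$. Since $\Gamma_{\Q}$
  realizes all four values of $(\eta, \eps)$, we get $\Hm = C_2 \times \sO_h$
  and $\Hm = C_2 \times \sD_{6h}$. Every crystallographic point group lies in
  $\sO_h$ or $\sD_{6h}$, so every group of type $\ty{L}$ is in $\Pc$.
\end{example}

\begin{example}\label{ex:48}
  The curve $y^4 = x^3 + 1$ covers the elliptic curve $E$ with $j = 0$. The
  differentials $dx/y^3$ and $x \, dx/y^3$ span the cotangent space of the
  complement $S$. The automorphism $y \mapsto iy$ multiplies both by $i$, so
  $S$ is isogenous to the square of a curve with CM by $\Q(i)$. The type is
  therefore $\ty{L}$. The automorphism group acts on the $x$-line through
  $\sT$, and $\Gamma_{\Q}$ realizes all values of $(\eta, \eps)$. Hence $\#\Hm
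  \ge 48$. By Lemma \ref{lem:cubic}, $\Hm$ is the group with $P = \sO_h$ and
  $\eta = \sgn \circ \pi$.
\end{example}

\subsection{Gluing along $2$-torsion}

We recall a construction from \cite[\S 1]{hss}. Let $E$ be an elliptic curve,
let $S$ be a principally polarized abelian surface, and let $0 \neq e \in
S[2]$. For any isomorphism $\ell : E[2] \to e^{\perp}/\langle e \rangle$, the
group
\begin{equation}\label{eq:hss}
  \{ (x, y) \in E[2] \times e^{\perp} : \ell(x) = y + \langle e \rangle \}
\end{equation}
is maximal isotropic. It is Galois stable if $e$ is rational and $\ell$ is
equivariant. The quotient of $E \times S$ by this group is principally
polarized. The curve $E$ embeds in the quotient and inherits twice its
principal polarization, so it does not split off.

\begin{proposition}\label{prop:two}
  Let $S$ be a principally polarized abelian surface over $k$ that is simple
  over $k$. Suppose that its endomorphism field $K$ has $2$-power degree over
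  $k$. Then $\SU(2) \times \ST(S) \in \Jc$. If $i \notin K$, then also $N
  \times \ST(S) \in \Jc$.
\end{proposition}

\begin{proof}
  An extension of odd degree changes neither $\ST(S)$ nor the hypotheses. So we
  may assume that $\Gamma_k$ acts on $S[2]$ through a $2$-group. It then fixes
  some $e \neq 0$. The action on $e^{\perp}/\langle e \rangle$ has order at
  most $2$, and is cut out by $k(\sqrt{b})$ for some $b \in k^*$. For $t \in k$
  with $t^2 \neq b$, the curve
  \[
    E : y^2 = x \, ((x - t)^2 - b)
  \]
  admits an equivariant isomorphism $\ell$. If $\Hom(E_{\Qbar}, S_{\Qbar}) =
  0$, then $E$ is the only Galois stable elliptic subvariety of the quotient by
  \eqref{eq:hss}. The quotient is then indecomposable by Lemma \ref{lem:indec}.

  The $j$-invariant of $E$ has a pole at $t = \infty$, so we can make it
  non-integral at a prime of good reduction of $S$. Then $E$ has no CM and is
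  not a geometric factor of $S$, which gives the first group. For $t = 0$ the
  curve $E$ has CM by $\Q(i)$. If $i \notin K$, this gives the second group.
\end{proof}

We apply this to four surfaces.
\begin{itemize}
  \item A general Jacobian over $\Q$ gives the groups $\ty{C}$ and $\ty{D}$ in
    \eqref{eq:max}.
  \item The Weil restriction of a general elliptic curve over $\Q(\sqrt{2})$
    gives the group $\ty{F}$.
  \item The Jacobian of $y^2 = x^5 + 1$ gives $\SU(2) \times F_{ac}$ and $N
    \times F_{ac}$.
  \item The first product in Example \ref{ex:prod} has a model with $H = C_2
    \times \sD_{4h}$. Its surface factor satisfies $i \notin K$, so $C_2 \times
    \sD_{4h} \in \Jc$.
\end{itemize}

\begin{proposition}\label{prop:sd}
  The group $(\sD_{4h}, 2')$ belongs to $\Jc$.
\end{proposition}

\begin{proof}
  Let $M = \Q(\sqrt{-2})$. As in Example \ref{ex:lattices}, the $2$-group $H =
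  (\sD_{4h}, 2')$ acts on the self-dual lattice $\Lambda_S = \Oc$. It fixes a
  non-zero $e \in \Oc/2\Oc$, and acts on $e^{\perp}/\langle e \rangle$ through
  a subgroup of some group $\langle \tau \rangle$ of order $2$. Let $\Lambda_E
  = \Z[2\sqrt{-2}]$, with its principal polarization. The group $H$ acts on it
  through $\langle c \rangle$, and this action is trivial modulo $2$.

  The $2$-adic unit $s = 1 + 2\sqrt{-2}$ acts trivially on $\Oc/2\Oc$, and with
  order $2$ on $\Lambda_E/2\Lambda_E$. Choose $\ell$ so that it carries $s$ to
  $\tau$. Then for each $h \in H$, one of $h$ and $sh$ preserves
  \eqref{eq:hss}. Lemma \ref{lem:cm}, with $s_p = 1$ for odd $p$, shows that
  the quotient has $H \subset \Hm$. Its only $H$-stable elliptic subvariety is
  $E$, so it is indecomposable by Lemma \ref{lem:indec}.
\end{proof}

\subsection{Gluing along $3$-torsion}

Let $E$ and $E'$ be elliptic curves, with lattices $L$ and $L'$ and principal
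Riemann forms $\psi_1$ and $\psi_2$. Let $A_2$ be the hexagonal root lattice.
The group $A_2^{\#}/A_2$ is generated by a vector $v$ of norm $2/3$, and the
Weyl group $\Sym(3)$ acts trivially on it. Given a symplectic isomorphism
$\theta : L/3L \to L'/3L'$, put
\begin{equation}\label{eq:three}
  \Lambda = \{ (x/3, y) : x \in L, \ y \in L' \otimes A_2^{\#}, \
  y \equiv \theta(x) \otimes v \bmod L' \otimes A_2 \} .
\end{equation}
We use the form $3\psi_1$ on the first summand, and the product of $\psi_2$
with the inner product on the second. This form is integral on $\Lambda$
because $1/3 + 2/3 = 1$. The lattice $L \oplus (L' \otimes A_2)$ has index $81$
in its dual and index $9$ in $\Lambda$, so $\Lambda$ is self-dual. We obtain a
principally polarized threefold with an action of $\Sym(3)$, from which $E$
does not split off.

\begin{proposition}\label{prop:three}
  The groups $(\sD_{3h}, 4)$ and $(\sD_{3h}, 3)$ of type $\ty{N}$ and the group
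  $C_2 \times \sD_{3h}$ of type $\ty{L}$ belong to $\Jc$.
\end{proposition}

\begin{proof}
  For each of these groups $E$ is the only stable elliptic subvariety. By Lemma
  \ref{lem:indec}, it suffices to find the group in $\Hm$ for a suitable
  lattice \eqref{eq:three}.

  Let $\zeta$ be $i$ or $\omega$. Take $L' = \Z[\zeta]$ and $L = \Z[2\zeta]$,
  so that $\psi_2 = 2\psi_1$. The map $\theta(x) = \bar{x}$ is symplectic
  because $-2 \equiv 1 \pmod 3$. The lattice $\Lambda$ is preserved by
  $\Sym(3)$ and by $c$, and these generate the point group $\sD_{3h}$. The map
  $f = \diag(1, \zeta, \zeta)$ preserves $\Lambda_p$ for $p \neq 3$. The map
  $sf$ preserves $\Lambda_3$ whenever $s$ is a $3$-adic unit with $\bar{s} =
  s\zeta$. We can take $s = 1 - i$ and $s = \omega$, respectively. Lemma
  \ref{lem:cm} now gives the two groups of type $\ty{N}$.

  For the last group, let $E$ and $E'$ be curves over $\Q$ of conductors $32$
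  and $49$, with CM by $\Q(i)$ and $\Q(\sqrt{-7})$. Both have good
  supersingular reduction at $3$. So in both cases the image of $\Gamma_{\Q}$
  in $\GL_2(\F_3)$ is the full normalizer of a non-split Cartan subgroup
  \cite[\S 1.11]{serre72}, which has order $16$. The field $\Q(E[3]) \cap
  \Q(E'[3])$ is a Galois $2$-extension of $\Q$ that is unramified at all finite
  primes other than $3$. It therefore equals $\Q(\omega)$.

  It follows that $\Gamma_{\Q(\omega)}$ acts on $E[3] \times E'[3]$ through all
  of $Q_8 \times Q_8$. The characters $\eta$ and $\eps$ are non-trivial on the
  respective factors. The group $\SL_2(\F_3)$ permutes the three non-trivial
  characters of $Q_8$ transitively, so we can choose $\theta$ such that it does
  not carry $\eta$ to $\eps$. The stabilizer of $\theta$ then realizes all four
  values of $(\eta, \eps)$. Together with $\Sym(3)$ it generates $C_2 \times
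  \sD_{3h}$.
\end{proof}

\section{Gluing via auxiliary primes}\label{sec:large}

In this section $A$ is a principally polarized threefold over $k$, with $H =
H(A)$ and endomorphism field $K$. We assume that $A_{\Qbar}$ is isogenous to a
product of elliptic curves, among which at most two isogeny classes have no CM.
The prime $p$ is sufficiently large and splits completely in a sufficiently
large number field. Each normal form used below holds for $(V, \psi, D, H)$
after extending scalars to some number field, and hence holds for $\Lambda_p$.

\subsection{The construction}

\begin{lemma}\label{lem:image}
  Every similitude of $\Lambda_p$ that induces an element of $H$ on $D$ comes
  from $\Gamma_k$.
\end{lemma}

\begin{proof}
  It suffices to treat the similitudes that commute with $D$. Let $E_i$ be the
  distinct elliptic factors of $A_K$. Such a similitude is a tuple $(\gamma_i)$
  of automorphisms of their Tate modules with a common determinant, where
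  $\gamma_i$ is diagonal if $E_i$ has CM.

  By Serre's open image theorems for one curve and for two non-isogenous curves
  \cite[\S\S 4, 6]{serre72}, \cite{faltings}, the image of $\Gamma_K$ in the
  factors without CM contains $\prod \SL_2(\Z_p)$. Taking commutators, we see
  that the image of $\Gamma_K$ itself contains this group.

  The inertia group at a prime $\mathfrak{p} \mid p$ of $K$ acts on one
  eigenline of each CM factor by the cyclotomic character, which is surjective,
  and trivially on the other. Which eigenline is which depends on the
  restriction of $\mathfrak{p}$ to the CM field. At most three distinct
  imaginary quadratic fields are involved, and they are linearly disjoint. So
  all choices of eigenlines occur. The resulting cocharacters generate the
  cocharacter lattice of the remaining split torus, and the lemma follows.
\end{proof}

\begin{definition}
  A \defi{gluing datum} at $p$ is a decomposition $\Lambda_p = \Pi_1 \perp
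  \Pi_2 \perp \Pi_3$ into planes, with an isomorphism $\varphi : \Pi_1 \to
  \Pi_2$ such that $\varphi^* \psi = -\psi$. It is \defi{admissible} if every
  element of $H$ is induced by a similitude of $\Lambda_p$ that preserves the
  $\Pi_i$ and commutes with $\varphi$.
\end{definition}

\begin{proposition}\label{prop:glue}
  Given an admissible gluing datum, there is a self-dual lattice $\Lambda'
  \subset V$ that agrees with $\Lambda$ away from $p$, and for which $A' =
  V_{\R}/\Lambda'$ has the following properties.
  \begin{enumerate}
    \item $H \subset \Hm(A')$.
    \item An elliptic subvariety of $A$ with Tate module $\Pi_1$ or $\Pi_2$
      corresponds to one that does not split off from $A'$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Put
  \[
    \Lambda'_p = \{ p^{-1}(x + \varphi x) + p(y - \varphi y) : x, y \in \Pi_1 \}
    \oplus \Pi_3 .
  \]
  The graphs of $\varphi$ and $-\varphi$ are isotropic, and $\psi(x + \varphi
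  x, y - \varphi y) = 2\psi(x, y)$. So $\Lambda'_p$ is self-dual. Its
  stabilizer in $\Gamma_k$ surjects onto $H$ by admissibility and Lemma
  \ref{lem:image}, which gives (i). For $i = 1, 2$ we have $\Lambda'_p \cap
  \Q_p \Pi_i = p\Pi_i$, which gives (ii).
\end{proof}

An elliptic subvariety that fails to split off at some prime other than $p$
still fails to do so in $A'$. By Lemma \ref{lem:models} we may also repeat the
construction at a second prime.

\subsection{Admissible gluing data}

Call a plane \defi{framed} if it is given as a direct sum of two lines. An
automorphism has \defi{sign} $1$ if it preserves both lines, and sign $-1$ if
it exchanges them. The Tate module of a CM elliptic curve is framed by its
eigenlines, and the sign is the action on the CM field.

\begin{lemma}\label{lem:harm}
  Between any two framed symplectic planes over $\Z_p$ there is an isomorphism
  $\varphi$ that negates the form and has the following property. Every pair of
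  signs is realized by a pair of automorphisms that correspond under $\varphi$.
\end{lemma}

\begin{proof}
  Let $f_1, f_2$ span the lines of the second frame. Choose $\varphi$ so that
  it sends the first frame to the lines spanned by $f_1 \pm f_2$. Rescaling it
  on one line makes it negate the form. In the basis $f_1, f_2$, the matrices
  \[
    \begin{pmatrix} 1 & 0 \\ 0 & 1 \end{pmatrix}, \quad
    \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}, \quad
    \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}, \quad
    \begin{pmatrix} 0 & -1 \\ 1 & 0 \end{pmatrix}
  \]
  realize the four pairs of signs.
\end{proof}

Let $S$ be a surface that is geometrically isogenous to the square of an
elliptic curve. Then $\Lambda_{S,p} = X \otimes Y$, where $Y$ is a symplectic
plane and $X$ is a quadratic plane with isotropic basis $x_+, x_-$ and $(x_+,
x_-) = 1$. Let $w$ exchange $x_+$ and $x_-$. The similitudes that induce a
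given $h$ are as follows.
\begin{itemize}
  \item If $S$ has CM, then by \eqref{eq:gxs} they are the maps $t \otimes q$
    if $\eps(h) = 1$ and the maps $tw \otimes q$ if $\eps(h) = -1$. Here $t$ is
    any diagonal matrix and $q \in \SL(Y)$ lifts $\pi(h)$. If $P$ is axial, we
    let $y_1, y_2$ be an eigenbasis for the rotations about the axis. Then $q$
    has sign $\delta(h)$ for this frame.
  \item If $S$ has no CM, then its endomorphisms act on $X$, and $h$ is induced
    by an orthogonal similitude $o$ of $X$. The similitudes in question are the
    maps $o \otimes \gamma$ with $\gamma \in \GL(Y)$. We write $\eps(h)$ for
    the sign of $o$, and let $y_1, y_2$ be any basis of $Y$.
\end{itemize}
We will use the two unimodular planes
\begin{equation}\label{eq:planes}
  \Pi = (x_+ + x_-) \otimes Y, \qquad
  \Pi' = \Z_p (x_+ \otimes y_1) \oplus \Z_p (x_- \otimes y_2) .
\end{equation}

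\begin{proposition}\label{prop:prod}
  The following groups belong to $\Jc$:
  \begin{enumerate}
    \item the groups $\ty{K}$ in \eqref{eq:max}, and the group of type $\ty{L}$
      with $P = \sD_{6h}$ and $\eta = \delta$;
    \item the groups $\ty{I}$ and $\ty{J}$ in \eqref{eq:max}, and the group
      $C_2 \times \sC_{6v}$ of type $\ty{L}$;
    \item the groups $\SU(2) \times F_{a,b}$ and $N \times F_{a,b}$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Each group in (i) and (ii) is realized by a product $E \times S$, where $S$
  is a genus-$2$ Jacobian that is geometrically isogenous to a square. For
  types $\ty{K}$ and $\ty{L}$ use Example \ref{ex:prod}. For types $\ty{I}$ and
  $\ty{J}$ use the curves $y^2 = x^5 + x^3 + 2x$ and $y^2 = x^6 + x^3 - 2$,
  which realize $J(E_4)$ and $J(E_6)$ over $\Q$ \cite{fkrs}.

  In each case $S$ has at most two $H$-stable elliptic subvarieties. They do
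  not split off, because $S$ is a Jacobian, and for large $p$ they still do not
  split off after gluing. By Proposition \ref{prop:glue} and Lemma
  \ref{lem:indec}, it is enough to find an admissible datum with $\Pi_1 =
  \Lambda_{E,p}$. Note that a similitude of $\Lambda_{S,p}$ that preserves
  $\Pi_2$ extends through $\varphi$ to a similitude of $\Lambda_p$. If $E$ has
  no CM, there is no further condition. If $E$ has CM, the extension must have
  sign $\eta(h)$ on $\Pi_1$.

  For (i), take $\Pi_2 = \Pi$. The maps $1 \otimes q$ and $w \otimes q$
  preserve this plane and act on it as $q$. This settles type $\ty{K}$. In type
  $\ty{L}$, let $\varphi$ send the frame of $\Pi_1$ to the frame given by $y_1$
  and $y_2$. The sign on $\Pi_1$ is then $\delta(h) = \eta(h)$.

  For (ii), take $\Pi_2 = \Pi'$. Any automorphism of $\Pi'$ of sign $\eps(h)$
  is the restriction of a similitude that induces $h$. If $S$ has no CM, this
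  follows by choosing $\gamma$. If $S$ has CM, it follows by choosing $t$,
  because $\delta = \eps$. Now apply Lemma \ref{lem:harm}.

  For (iii), take a product of three geometrically non-isogenous elliptic
  curves over $\Q$, of which two or three have CM. Let the $\Pi_i$ be their
  Tate modules. Lemma \ref{lem:harm} gives an admissible datum, since on
  $\Pi_3$ any sign can be combined with any determinant. Glue the first curve
  to the second at one prime, and the second to the third at another. Then none
  of the three splits off.
\end{proof}

\begin{proposition}\label{prop:cube}
  The group $\sD_6$ of type $\ty{M}$ belongs to $\Jc$. So do the groups $\TT[6]
  \rtimes \langle c \rangle$ and $\langle \diag(1, \zeta_{12}, \zeta_{12}^7)
  \rangle \rtimes \langle c \rangle$ of type $\ty{N}$.
\end{proposition}

\begin{proof}
  Let $S$ be the Jacobian of a curve $y^2 = x^6 + bx^3 + 1$ without CM, and let
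  $E$ be an isogeny factor of $S$. The automorphism group of the curve is
  dihedral of order $12$. Acting on $E \times S$, it gives the group $H =
  \sD_6$ of type $\ty{M}$. We have $\Lambda_p = (\Z_p x_0 \perp X) \otimes Y$
  with $(x_0, x_0) = 1$, and $H$ is generated by $\diag(1, \zeta_6,
  \zeta_6^{-1})$ and $1 \oplus w$. Put $\Pi_1 = x_0 \otimes Y$ and $\Pi_2 =
  \Pi'$, and define
  \[
    \varphi(x_0 \otimes y_1) = x_- \otimes y_2, \qquad
    \varphi(x_0 \otimes y_2) = x_+ \otimes y_1 .
  \]
  This map negates $\psi$. It commutes with $\diag(1, \zeta_6, \zeta_6^{-1})
  \otimes \diag(1, \zeta_6)$, and with the product of $1 \oplus w$ and the
  exchange of $y_1$ and $y_2$. So the datum is admissible. The only $H$-stable
  elliptic subvariety is $E$, and Lemma \ref{lem:indec} applies.

  The two groups of type $\ty{N}$ lie in the group $\TT[6] \rtimes (\Sym(3)
  \times \langle c \rangle)$ of Example \ref{ex:fermat}. For the second one,
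  use the generators
  \[
    1 \oplus \omega \begin{pmatrix} 0 & -1 \\ 1 & 0 \end{pmatrix}
    \qquad \text{and} \qquad c \cdot \diag(1, 1, -1) .
  \]
  So both are realized by principally polarized threefolds. Diagonalize $H_0$,
  and let $\chi_1, \chi_2, \chi_3$ be its characters. Then $\Lambda_p$ is an
  orthogonal sum of planes $\Pi_i$ with symplectic bases $e_i, f_i$, as
  follows. An element $h \in H_0$ is induced by
  \[
    e_i \mapsto \alpha \chi_i(h) e_i, \qquad
    f_i \mapsto \beta \chi_i(h)^{-1} f_i
  \]
  for any units $\alpha$ and $\beta$, and the antilinear generator is induced
  by $e_i \leftrightarrow f_i$. Put $\varphi(e_1) = f_2$ and $\varphi(f_1) =
  e_2$. This map negates $\psi$ and commutes with the exchange. It commutes
  with the first map when $\beta = \alpha \chi_1(h) \chi_2(h)$. So the datum is
  admissible.

  For the second group, the eigenvalues $\zeta_{12}$ and $\zeta_{12}^7$ do not
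  lie in $M = \Q(\omega)$. Only $\Pi_1$ then belongs to a stable elliptic
  subvariety, and one gluing suffices. For the first group the stable elliptic
  subvarieties are the three coordinate curves. We also glue the second of them
  to the third at another prime. In both cases the result is indecomposable by
  Lemma \ref{lem:indec}.
\end{proof}

\subsection{Proof of the Main Theorem}

The $19$ groups in \eqref{eq:max} belong to $\Jc$ by Example \ref{ex:easy} and
Propositions \ref{prop:two}, \ref{prop:prod} and \ref{prop:cube}. Hence so do
all $117$ groups that are not of type $\ty{L}$ or $\ty{N}$.

\begin{proof}[Proof of Theorem \ref{thm:L}]
  All groups are in $\Pc$ by Example \ref{ex:prod}, and the conditions are
  necessary by Proposition \ref{prop:notL}. A group satisfying (i) lies in $C_2
  \times \sD_{4h}$, which was treated after Proposition \ref{prop:two}. A group
  satisfying (ii) lies in the group of Example \ref{ex:48}. A group satisfying
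  (iii) lies in $C_2 \times \sC_{6v}$, in $C_2 \times \sD_{3h}$, or in the
  group with $P = \sD_{6h}$ and $\eta = \delta$. These are in $\Jc$ by
  Propositions \ref{prop:three} and \ref{prop:prod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:N}]
  The negative assertions are Propositions \ref{prop:five}, \ref{prop:heis},
  \ref{prop:notP} and \ref{prop:notJ}. The positive assertions for (N3) follow
  from Examples \ref{ex:fermat} and \ref{ex:lattices}.

  For (N2), restricting $P$, $r$ and $\chi$ shows that every group in the
  indicated column of Table \ref{tab:N} lies in one of the following groups:
  \[
    \begin{array}{ll}
      \Jc: & (\sD_{4h}, 4'), \ (\sD_{4h}, 2'), \ (\sD_{3h}, 4), \ (\sD_{3h}, 3); \\
      \Pc \setminus \Jc: & (\sD_{6h}, 6'), \ (\sO_h, 2'); \\
      \Ac \setminus \Pc: & (\sO_h, 4'), \ (\sT_d, 6) .
    \end{array}
  \]
  These were realized in Examples \ref{ex:fermat} and \ref{ex:lattices} and
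  Propositions \ref{prop:sd} and \ref{prop:three}.

  For (N1) we may assume that $c \in H$. The group $\TT[4]$ and the first group
  in \eqref{eq:cyclic} are covered by the Fermat and Klein quartics. The next
  three groups in \eqref{eq:cyclic} occur in $(\sD_{4h}, 4')$, $(\sD_{4h}, 2')$
  and $(\sD_{3h}, 4)$, as inverse images of point groups $\sC_{2v}$, $\sC_{4v}$
  and $\sC_{3v}$. The last group in \eqref{eq:cyclic} and $\TT[6]$ are covered
  by Proposition \ref{prop:cube}.
\end{proof}

It remains to count. Theorem \ref{thm:L} imposes a condition for ten point
groups. The numbers of groups of type $\ty{L}$ with these point groups are
\[
  \begin{array}{c|cccccccccc}
    P & \sT & \sT_h & \sT_d & \sO & \sO_h & \sC_{3i} & \sD_{3d} & \sC_{6h} & \sD_6 & \sD_{6h} \\ \hline
    \text{number} & 2 & 3 & 3 & 3 & 5 & 3 & 5 & 5 & 4 & 7
  \end{array}
\]
and for each $P$ exactly one of them is in $\Jc$. So $40 - 10 = 30$ groups of
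type $\ty{L}$ are excluded, and $92$ remain.

In (N3) there are $14$ groups with $9 \nmid \#H$, a further $19$ monomial
groups, and $7$ Hessian groups. In type $\ty{N}$ we therefore have $44 + 40 +
14 = 98$ groups in $\Jc$, then $98 + 27 + 19 = 144$ groups in $\Pc$, and $144 +
15 + 7 = 166$ groups in $\Ac$. This proves the Main Theorem.

Finally, every group in $\Jc$ lies in one of those that we have realized. The
orders of the latter divide $192$, except for $\PGL_2(\F_7)$, $\TT[6] \rtimes
\langle c \rangle$ and $(\sD_{3h}, 3)$, which have orders $336$, $72$ and $36$.
The Fermat quartic gives order $192$. This proves the Corollary.

\end{document}
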